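# Tight space bounds for ℓ₂ heavy hitters in insertion-only streams

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the space needed to maintain a count vector $f$ with error $\varepsilon\|f\|_2$ in every coordinate, and to find its $\ell_2$ heavy hitters. For failure probability $\delta$, both problems require
$$\Theta\Big(\varepsilon^{-2}\big(\log n+\log\tfrac1{\varepsilon\delta}\cdot\log\log n\big)\Big)$$
bits, provided $n^{-1/2+\Omega(1)}\le\varepsilon\le\log^{-7/2}n$ and $n^{-O(1)}\le\delta\le1/3$. Both bounds are new. The algorithm replaces a factor $\log n$ in the bounds of CountSketch and BPTree by $\log\log n$. The lower bound shows that $O(\varepsilon^{-2})$ words do not suffice in general.

## 1. Introduction

A stream of at most $n$ items from $[n]$ defines a count vector $f$. Polynomially longer streams are covered by enlarging $n$. We write $\|\cdot\|$ for the Euclidean norm.

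Morris [1] showed that one count can be approximated in $O(\log\log n)$ bits. Wang [2] showed that $d$ counts with Euclidean error $\sigma\|f\|$ take $\log\log n+\Theta(d\log\sigma^{-1})$ bits. To avoid the linear dependence on the dimension, one bounds the error coordinate by coordinate. This gives two classical problems, each to be solved in one pass with probability $1-\delta$.

* **Counting.** Output $\hat f$ with $\|\hat f-f\|_\infty\le\varepsilon\|f\|$.
* **Heavy hitters.** Output at most $9/\varepsilon^2$ items, including every $x$ with $f_x\ge\varepsilon\|f\|$.

Counting with accuracy $\varepsilon/3$ solves heavy hitters: output the items with the largest estimates. Our bounds also hold if items below $\varepsilon\|f\|/2$ must be excluded from the list.

**Previous results.** CountSketch [3] uses $O(\varepsilon^{-2}\log(n/\delta)\log n)$ bits. For constant $\delta$ this is optimal when deletions are allowed [4]. For insertion-only streams, the best known heavy hitters algorithm is BPTree [6], which improves on [5] and uses $O(\varepsilon^{-2}\log\frac1{\varepsilon\delta}\log n)$ bits.

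In our parameter range the known lower bounds are $\Omega(\varepsilon^{-2}\log n)$, from the output size, and $\Omega(\varepsilon^{-2}\log\frac1\delta)$ [7]. It has been open whether $O(\varepsilon^{-2}\log n)$ bits suffice. For $\varepsilon\ge2^{-O(\sqrt{\log n})}$, this bound was achieved on random-order streams by Braverman, Garg and Woodruff [8]. Velusamy and Yu [9] extended it to streams in which only the heavy items are randomly placed, given a random oracle and advance knowledge of $\|f\|$.

**New results.**

**Theorem 1.** For all $\varepsilon,\delta\in(0,1/2)$ there is a one-pass algorithm using
$$O\Big((\varepsilon^{-2}+\log^7n)\big(\log n+\log\tfrac1{\varepsilon\delta}\log\log n\big)\Big)$$
bits, including stored randomness, with the following guarantee. On every stream, with probability $1-\delta$, it maintains estimates satisfying $f_x-\varepsilon\|f\|\le\hat f_x\le f_x$ for all $x$ at all times.

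**Theorem 2.** Fix $\gamma,C>0$. Let $n$ be large, $n^{-1/2+\gamma}\le\varepsilon\le1/16$, and $n^{-C}\le\delta\le1/3$. Every one-pass heavy hitters algorithm uses
$$\Omega\Big(\varepsilon^{-2}\big(\log n+\log\tfrac1{\varepsilon\delta}\log\log n\big)\Big)$$
bits, even with free access to a random string.

The bounds match for $\varepsilon\le\log^{-7/2}n$. Within that range, in units of $\varepsilon^{-2}$ bits:

| Regime | Previous lower bound | Previous upper bound | Tight bound |
|---|---|---|---|
| $\delta=1/3$, $\varepsilon\ge n^{-1/\log\log n}$ | $\log n$ | $\log\frac1\varepsilon\log n$ | $\log n$ |
| $\delta=1/3$, $\varepsilon=n^{-\Theta(1)}$ | $\log n$ | $\log^2n$ | $\log n\log\log n$ |
| $\delta=n^{-\Theta(1)}$ | $\log n$ | $\log^2n$ | $\log n\log\log n$ |

We do not settle the range $\varepsilon>\log^{-7/2}n$. There, for constant $\delta$, BPTree is within a factor $O(\log\log n)$ of optimal. Our update time is polynomial and is not optimized.

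Throughout, $n$ is sufficiently large and $\lesssim$ hides absolute constants. Sections 2 and 3 are independent and use separate notation.

## 2. The lower bound

The hard stream contains bursts of noise at many time scales. Each heavy item appears in widely spaced bursts at one random scale. A small memory can keep only weak evidence about a finished burst, so the algorithm has two options. It can add up weak evidence, which costs memory at every time lag. Or it can examine the same item repeatedly, which it can afford at only a few scales.

Adding information costs over scales follows [8, 10]. Switching the heavy item off half of the time follows [7]. Conditioning on the first failure is in the spirit of [11].

### 2.1 Products of likelihood ratios

Let $\chi(y)=y^2$ for $|y|\le1$ and $\chi(y)=2|y|-1$ otherwise. Let $\varphi(z)=z\ln z-z+1$. We use four elementary facts.

* **(H1)** $\chi$ is even and convex, $\chi(y)\le2|y|$, $|y|\le\sqrt{\chi(y)}+\chi(y)$, and $\chi(cy)\le\max(|c|,c^2)\chi(y)$.
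* **(H2)** $Y\mapsto\sqrt{\mathbb E\chi(Y)}$ satisfies the triangle inequality, since $\sqrt\chi$ is subadditive.
* **(H3)** Martingale differences satisfy $\mathbb E\chi(\sum d_l)\le4\sum\mathbb E\chi(d_l)$, since $\chi(a+d)\le\chi(a)+\chi'(a)d+4\chi(d)$.
* **(H4)** $\chi(z-1)\le6\varphi(z)$ for $z\ge0$, and $z\le2\varphi(z)/\ln A$ for $z\ge A\ge8$.

**Lemma 3.** Let $\Lambda_l=1+\xi_l\ge0$, for $l\le m$, be adapted to $(\mathcal G_l)$, with $\mathbb E[\xi_l\mid\mathcal G_{l-1}]=0$. Put
$$u_l=\mathbb E[\chi(\xi_l)\mid\mathcal G_{l-1}],\qquad U=\sum_lu_l,\qquad R=\prod_l\Lambda_l-1-\sum_l\xi_l.$$
Let $0<\theta\le1$ and $A\ge8$. Then:

(a) $\mathbb E\chi(\prod_l\Lambda_l-1)\lesssim\mathbb E\min(1,U)$.

(b) If $U\le\theta$ always, then $\mathbb E\chi(R)\lesssim\theta^{1/6}\,\mathbb EU$.

(c) In general,
$$\mathbb E\chi(R)\lesssim\Big(\theta^{1/6}+\frac1{\ln A}\Big)\sum_l\mathbb E\varphi(\Lambda_l)+\frac{A^2}\theta\,\mathbb E[U;U>\theta].$$

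*Proof.* Write $Y_l=\Lambda_1\cdots\Lambda_l$. In (a) and (b), $F$ is the event that the stated stopping condition is ever met, and $\tau=m$ outside $F$.

(a) Stop at the first $\tau$ with $Y_\tau\ge2$ or $u_1+\dots+u_\tau\ge1$. Since $u_l\le4$, we have $\sum_{l\le\tau}u_l\le5\min(1,U)$. Applying (H3) to $Y_\tau-1=\sum_{l\le\tau}Y_{l-1}\xi_l$ gives $\mathbb E\chi(Y_\tau-1)\lesssim\mathbb E\min(1,U)$. Also,
$$\mathbb E\chi(Y_m-Y_\tau)\le4\mathbb E[Y_\tau;F]\le8\mathbb E\chi(Y_\tau-1)+8\Pr(U\ge1).$$
Now apply (H2).

(b) Let $\eta=\theta^{1/6}$, and stop at the first $\tau$ with $|Y_\tau-1|>\eta$. Then
$$R=\sum_{l\le\tau}(Y_{l-1}-1)\xi_l+Y_\tau\Big(\prod_{l>\tau}\Lambda_l-1\Big)-\sum_{l>\tau}\xi_l.$$
The first term has $\mathbb E\chi\le4\eta\,\mathbb EU$. The other two vanish outside $F$.

Given $\mathcal G_\tau$, both $\prod_{l>\tau}\Lambda_l-1$ and $\sum_{l>\tau}\xi_l$ have $\mathbb E\chi\lesssim\theta$, by (a) and (H3). By (H1), their conditional $L^1$ norms are $O(\sqrt\theta)$. Moreover,
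$$\mathbb E[1+Y_\tau;F]\le3\eta^{-2}\,\mathbb E\chi(Y_\tau-1)\le48\eta^{-2}\,\mathbb EU.$$
So the last two terms have $L^1$ norm $\lesssim\sqrt\theta\,\eta^{-2}\mathbb EU=\eta\,\mathbb EU$.

(c) Put $\Phi=\sum\mathbb E\varphi(\Lambda_l)$, so that $\mathbb EU\le6\Phi$. Define
$$O=\{U>\theta\},\qquad d_l=\xi_l\mathbf 1[u_1+\dots+u_l\le\theta],\qquad Y=\prod(1+d_l),\qquad R'=Y-1-\sum d_l.$$
Then $R=R'-\sum(\xi_l-d_l)+(Y_m-Y)$. By (b), $\mathbb E\chi(R')\lesssim\theta^{1/6}\Phi$. By (H3), the second term has $\mathbb E\chi\le4\mathbb E[U;O]$. Since the truncation is predictable, the third has $\mathbb E\chi\le4\mathbb E[Y;O]$.

To bound $\mathbb E[Y;O]$, write $\sum d_l=M'+M''$. Here $M'$ and $M''$ sum the conditionally centered versions of $d_l\mathbf 1[d_l\le A]$ and $d_l\mathbf 1[d_l>A]$, respectively. We have $\mathbb EM'^2\le A\,\mathbb EU$ and, by (H4), $\mathbb E|M''|\le4\Phi/\ln A$. Pointwise,
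$$Y\le2+A^2+M'^2/A^2+|M''|+\chi(R').$$
Hence $\mathbb E[Y;O]\lesssim A^2\Pr(O)+(1/\ln A+\theta^{1/6})\Phi$. Finally, $\Pr(O)\le\mathbb E[U;O]/\theta$. ∎

### 2.2 The hard distribution

Suppose the algorithm uses $S$ bits. On a stream of $q=\lfloor\varepsilon^{-2}\rfloor$ distinct items, every item is heavy. Fixing the best random string gives $2^S2^{9/\varepsilon^2}\ge\frac23\binom nq$, so $S=\Omega(\varepsilon^{-2}\log n)$.

We may therefore add a position counter to the state. Each transition then depends only on the state, the item and the random string. The algorithm ignores arrivals after the $n$th.

Choose the following parameters.

* $k=\lfloor1/(256\varepsilon^2)\rfloor$.
* $T$ is the largest power of two with $16kT^2\le n$. Thus $T\ge n^\gamma$.
* $s$ is the largest integer for which $D=2^s$ and $B=D^2$ satisfy $D^{2B+2}\le\sqrt T$. Thus $s=\Theta(\log\log n)$.

The stream has $H=DT$ *rounds*, and the items of each round are presented in sorted order. For $0\le b\le B+1$, let $\mathcal J_b$ be the partition of the rounds into intervals of length $\ell_b=D^{2b}$.

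**Noise.** Put $\lambda_0=kT/D$, and $\lambda_b=kT/(DB\ell_b)$ for $1\le b\le B$. For each $0\le b\le B$, $J\in\mathcal J_b$ and $y\in[n]$, independently draw $Z_{J,y}\sim\mathrm{Poisson}(\lambda_b/n)$. Insert $Z_{J,y}$ copies of $y$ in every round of $J$. Write $Z_J=(Z_{J,y})_y$.

**Signals.** Add $k$ independent signals, each generated as follows.

1. Choose $b\in[B]$ and $i\in[s]$ uniformly. Put $m=2^i$ and choose a uniform offset modulo $m$. These three choices are the signal's *type*.
2. Partition the rounds into *frames* of length $w=D\ell_b$. Using the offset, group the frames into *blocks* of $m$ consecutive frames, discarding incomplete blocks. A block has length at most $\ell_{b+1}$.
3. Choose a uniform item $x$. Switch each block on independently with probability $1/2$.
4. In each frame of a block that is on, choose uniformly one of the $D/2$ intervals of $\mathcal J_b$ in the first half of the frame. Insert $x$ once in each round of that interval.

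We check that the signals are heavy. A noise frequency has variance $v=2kT^2/n\le1$, mean at most $v$, and $r$th cumulant at most $\ell_B^{r-2}v$ for $r\ge2$. Its fourth moment is therefore at most $15Tv$. By Chebyshev's inequality, the noise has squared norm at most $5kT^2$, except with probability $O(1/T)$.

Each signal has at most $T$ occurrences. It has at least $T/4$ except with probability $e^{-\Omega(\sqrt T)}$. By counting colliding pairs, the signals have squared norm at most $2kT^2$, except with probability $k/n$.

So with probability $1-O(1/T)$ we have $\|f\|\le4\sqrt k\,T$, the stream has length at most $\|f\|^2\le n$, and all signals are heavy. The same holds if one signal is omitted. Put $\delta'=\delta+O(1/T)$.

**Isolating one signal.** The events "signal $r$ is the first whose item is missing from the output" are disjoint. Fix $r$ for which this event, called $E$, has probability at most $\delta'/k$. Let $x$ be the item of signal $r$. Let $\omega$ consist of the other signals and the algorithm's random string.

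In the *null experiment*, signal $r$ is not inserted. Then $x$ is independent of the output, so $E$ has probability at least $1-\delta'-9/(\varepsilon^2n)\ge1/2$.

Let $M_t$ be the memory after round $t$. Let $\mathcal K$ be the divergence $\mathrm{KL}(\text{null}\,\|\,\text{planted})$ between the laws of $(x,\omega,M_H)$, for a given type of signal $r$. Write $\langle\cdot\rangle$ for the average over types. Data processing gives
$$\mathcal K\ge\tfrac12\ln\frac1{\Pr_{\rm planted}(E\mid\text{type})}-\ln2.$$
By convexity,
$$\langle\mathcal K\rangle\ge\tfrac12\ln(k/\delta')-\ln2.\tag{1}$$

**Proposition 4.** $\langle\mathcal K\rangle\lesssim S/(ks)$.

This proves Theorem 2. If $k/\delta'\ge16$, then (1) gives
$$S\gtrsim ks\ln(k/\delta')=\Omega\big(\varepsilon^{-2}\log\tfrac1{\varepsilon\delta}\log\log n\big).$$
Otherwise $\varepsilon$ and $\delta$ are bounded below by constants, and the bound $\Omega(\varepsilon^{-2}\log n)$ suffices.

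### 2.3 The information budget

From now on, expectations refer to the null experiment and include the uniform choice of $x$. All conditional expectations also condition on $x$. Define
$$X_t=\big(\omega,\ M_t,\ (Z_J)_{J\supseteq\{t,t+1\}}\big).$$
This is a Markov chain, because $X_t$ is a function of $X_{t-1}$ and the noise that starts in round $t$. Let $(\mathcal F_t)$ be its filtration.

Let $L_t$ be the likelihood ratio of the transition $X_{t-1}\to X_t$ when one extra $x$ is inserted in round $t$. It exists because this insertion amounts to incrementing the Poisson variable $Z_{\{t\},x}$. Inserting $x$ throughout an interval $J$ has likelihood ratio $L_J=\prod_{t\in J}L_t$.

Order the noise intervals by starting round, breaking ties arbitrarily. For $\max J\le t\le H$, put
$$\iota_t(J)=I\big(Z_J;M_t\ \big|\ \omega,\ (Z_{J'}:J'\text{ precedes }J\text{ or }\max J'>t)\big).$$
By the chain rule,
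$$\sum_J\iota_t(J)\le S\quad\text{for every }t.\tag{2}$$

**Lemma 5.** If $J\in\mathcal J_b$, $a<\min J$ and $\max J\le t\le e$, then
$$\mathbb E\,\varphi\big(\mathbb E[L_J\mid X_a,X_e]\big)\le\iota_t(J)/\lambda_b.$$

*Proof.* The pair $Y=(X_a,X_e)$ is a function of $M_t$ and the variables conditioned on in $\iota_t(J)$. Those variables are independent of $Z_J$. Hence
$$\iota_t(J)\ge I(Z_J;Y)\ge\sum_yI(Z_{J,y};Y).$$
Let $\rho=\lambda_b/n$, and let $\Gamma_y(Y)$ be the likelihood ratio of $Y$ when $Z_{J,y}$ is incremented. The Poisson identity $\mathbb E[Zh(Z)]=\rho\,\mathbb Eh(Z+1)$ gives $\mathbb E[Z_{J,y}\mid Y]=\rho\Gamma_y$.

A distribution with mean $\rho z$ has divergence at least $\rho\varphi(z)$ from $\mathrm{Poisson}(\rho)$, by the variational formula with a linear test function. So $I(Z_{J,y};Y)\ge\rho\,\mathbb E\varphi(\Gamma_y)$.

Finally, $Z_J$ is not a component of $X_a$ or $X_e$, so $\Gamma_x=\mathbb E[L_J\mid X_a,X_e]$. Summing over $y$ proves the lemma. ∎

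### 2.4 Proof of Proposition 4

Fix a type and a block, with frame boundaries $t_0<\dots<t_m$. Let $L^{(l)}$ be the average of $L_J$ over the $D/2$ possible intervals in frame $l$. Put
$$\Lambda_l=\mathbb E[L^{(l)}\mid X_{t_{l-1}},X_{t_l}],\qquad\bar\Lambda_l=\mathbb E[L^{(l)}\mid X_{t_0},X_{t_m}],\qquad\bar\Lambda=\mathbb E\Big[\prod_l\Lambda_l\ \Big|\ X_{t_0},X_{t_m}\Big].$$
Under the planted law, the transition across the block has likelihood ratio $(1+\bar\Lambda)/2$. For $y\ge-1$ we have $y/2-\ln(1+y/2)\le\chi(y)$. The chain rule for divergence therefore gives
$$\mathcal K\le\sum_{\rm blocks}\mathbb E\chi(\bar\Lambda-1).$$

Use the notation of Lemma 3, with $\mathcal G_l=\mathcal F_{t_l}$. By the Markov property, $\mathbb E[\Lambda_l\mid X_{t_0},X_{t_m}]=\bar\Lambda_l$. Thus
$$\bar\Lambda-1=\sum_l(\bar\Lambda_l-1)+\mathbb E[R\mid X_{t_0},X_{t_m}].$$
Take $\theta=D^{-1/6}$ and $A=D^{1/8}$. By (H2), Jensen's inequality and Lemma 3(c),
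$$\mathcal K\lesssim\sum_{\rm blocks}\Big(\mathbb E\chi\Big(\sum_l(\bar\Lambda_l-1)\Big)+\frac1s\sum_l\mathbb E\varphi(\Lambda_l)+\frac{A^2}\theta\mathbb E[U;U>\theta]\Big).\tag{3}$$
We show that each of the three terms averages to $O(S/(ks))$.

For $r\ge1$, define
$$a_r=\frac4{Dw\lambda_b}\sum_{J\in\mathcal J_b}\ \sum_{t:\ (r-1)w\le t-\max J<(r-\frac12)w}\iota_t(J).$$
These numbers depend on the type only through $b$. Since $Dw\lambda_b=kH/B$, inequality (2) gives
$$\Big\langle\sum_ra_r\Big\rangle\le4S/k.\tag{4}$$

**The second term.** Apply Lemma 5 with the endpoints of a frame. Average over its $D/2$ intervals $J$ and over the $w/2$ times with $0\le t-\max J<w/2$. These times lie in the frame, because $J$ lies in its first half. Convexity of $\varphi$ gives $\sum_{\rm blocks}\sum_l\mathbb E\varphi(\Lambda_l)\le a_1$. Now use (4).

**The first term.** Let $q_r=\mathbb E\chi(\bar\Lambda_{m+1-r}-1)$. By (H2) and Cauchy–Schwarz,
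$$\mathbb E\chi\Big(\sum_l(\bar\Lambda_l-1)\Big)\le\Big(\sum_{r\le m}\sqrt{q_r}\Big)^2\le2\sqrt m\sum_{r\le m}\sqrt r\,q_r.$$
Apply (H4) and Lemma 5 with the endpoints of the block, averaging over the delays in the definition of $a_r$. Over the random offset, a given frame is $r$th from the end of a block with probability at most $1/m$. So the offset average of $\sum_{\rm blocks}q_r$ is at most $6a_r/m$.

The offset average of the first term is therefore at most $12\sum_{r\le m}\sqrt{r/m}\,a_r$. For every $r$, we have $\sum_{i:2^i\ge r}\sqrt{r/2^i}=O(1)$. Averaging over the $s$ values of $i$ and using (4) gives $O(S/(ks))$.

**The third term.** Define
$$\sigma_t=\mathbb E[\chi(L_t-1)\mid\mathcal F_{t-1}],\qquad\nu_J=\min\Big(1,\sum_{t\in J}\sigma_t\Big),\qquad g_b=\sum_{J\in\mathcal J_b}\mathbb E\nu_J.$$
The sequence $g_b$ is nonincreasing. Lemma 5 for single rounds gives
$$g_1\le\sum_t\mathbb E\sigma_t\le6HS/\lambda_0=6D^2S/k.$$
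Since $B=D^2$, telescoping gives
$$\langle g_b-g_{b+1}\rangle\le6S/k.\tag{5}$$

Inside each interval of $\mathcal J_{b+1}$, add up the values $\nu_J$, for $J\in\mathcal J_b$, from left to right. Let $\nu'_J$ be the increment of this running sum capped at $1$, and let $\nu''_J=\nu_J-\nu'_J$. Then
$$\sum_J\mathbb E\nu'_J=g_{b+1},\qquad\sum_J\mathbb E\nu''_J=g_b-g_{b+1}.$$
A block meets at most two intervals of $\mathcal J_{b+1}$, so its values $\nu'_J$ sum to at most $2$.

Let $v'_l=\mathbb E[\sum_{J\subset\text{frame }l}\nu'_J\mid\mathcal G_{l-1}]$ and $V'=\sum_lv'_l$. Define $V''$ likewise. By Jensen's inequality, $u_l$ is at most the average of $\mathbb E[\chi(L_J-1)\mid\mathcal G_{l-1}]$ over the $D/2$ possible intervals. Applying Lemma 3(a) conditionally to each $L_J$ gives
$$U\lesssim(V'+V'')/D.$$

For each $l$ we have $\mathbb E[\sum_{l'\ge l}v'_{l'}\mid\mathcal G_{l-1}]\le2$. Using this twice in $V'^3\le6\sum_{l_1\le l_2\le l_3}v'_{l_1}v'_{l_2}v'_{l_3}$ gives $\mathbb EV'^3\le24\,\mathbb EV'$.

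If $U\le\alpha+\beta$ with $\alpha,\beta\ge0$, then $U\mathbf 1[U>\theta]\le8\alpha^3/\theta^2+2\beta$. Consequently,
$$\sum_{\rm blocks}\mathbb E[U;U>\theta]\lesssim\frac{g_{b+1}}{D^3\theta^2}+\frac{g_b-g_{b+1}}D.$$
By (5) and the bound on $g_1$, the third term of (3) averages to
$$O\Big(\frac{A^2}{D\theta^3}\cdot\frac Sk\Big)=O\Big(D^{-1/4}\,\frac Sk\Big)=O\Big(\frac S{ks}\Big).$$
This proves Proposition 4 and Theorem 2. ∎

## 3. The algorithm

Let $\kappa=\Theta(\log^7n)$ be a power of two. The main component is a filter that spends $O(\log\log n)$ bits per potential heavy item.

**Proposition 6.** Let $T=2^h\in[2,n]$. There is a randomized filter using $O(\kappa\log\log n)$ bits that can be asked at any time whether it *accepts* a given item. For every fixed stream and item $x$:

(a) If $\|f\|^2\le\kappa T^2$ and $f_x=6T$, then $x$ is accepted at the end with probability at least $1/10$.

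(b) If $f_x<T/4$, then $x$ is ever accepted with probability at most $1/\kappa$.

The filter samples items and follows them while their counts keep doubling. It builds on sample-and-hold [12] and sample-and-check [8, 9]. In particular, [9] uses short fingerprints within public random sets, doubling windows, and time-sharing of full-size counters. To handle arbitrary arrival order, we add a clock that speeds up under congestion, a sampling rule based on dense dyadic intervals, and a counter that tolerates bursts.

### 3.1 Standard sketches

"With high probability" (whp) means probability $1-n^{-c}$, for any desired constant $c$.

The AMS sketch [13] and CountSketch [3] are linear sketches using $O(\eta^{-2}\log^2n)$ bits, including seeds. For a fixed count vector $v$, whp they estimate $\|v\|$ and every $v_y$ to within $\eta\|v\|$. We use two consequences.

**Trackers.** A *tracker* uses $O(\log^2n)$ bits. It gives $\|v\|$ to within 1%, and values $\underline v_y$ with
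$$v_y-\|v\|/20\le\underline v_y\le v_y.$$
To obtain these, take $\eta=1/100$ and subtract $1/50$ of the estimated norm from each coordinate estimate.

**Level sets** (as in [14]). Let $N_c=\#\{y:v_y\ge c\}$, and suppose $\|v\|^2\le Q$. A linear sketch of $O(\eta^{-2}\log^3n)$ bits gives whp an estimate with
$$N_c-\eta Q/c^2\le\hat N_c\le N_{c/2}+\eta Q/c^2.\tag{6}$$
To see this, sample coordinates pairwise independently at rate $\rho=\min(1,\Theta(c^2/(\eta^2Q)))$, with a large constant. With probability $0.99$ the sample has norm $O(c/\eta)$, so CountSketch estimates its coordinates to within $c/5$. Count the sampled coordinates with estimate at least $3c/4$, and divide by $\rho$. Since $N_{c/2}\le4Q/c^2$, Chebyshev's inequality gives (6) with probability $0.9$. Take the median of $O(\log n)$ copies.

Every vector sketched below comes from a contiguous segment of the stream, possibly restricted to one of $\mathrm{poly}(n)$ sets defined by independent hash functions. So whp all estimates are correct simultaneously, even though the segments are chosen adaptively.

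### 3.2 The clock

If an arrival would make the estimate of $\|f\|^2$ exceed $2\kappa T^2$, the filter ignores it and all later arrivals. We may thus assume $\|f\|^2\le3\kappa T^2$. In case (a), nothing is ignored.

The filter keeps an integer clock, initially $0$, and stamps each arrival with the current *tick*. For a set $I$ of ticks, $f(I)$ counts the arrivals so far with stamps in $I$.

Put $P=256\kappa$. For $0\le j\le h$, *epoch $e$ of level $j$* is the tick interval $[eP2^j,(e+1)P2^j)$. Let $e_j$ be the current epoch of level $j$. The *window* $W(j,e)$ is the union of epochs $e-1,e,e+1$. Write $W_j=W(j,e_j-1)$, and define
$$\mathrm{Load}_\alpha=\sum_{j=0}^h\sum_yf_y(W_j)\,\mathbf 1[f_y(W_j)\ge\alpha2^j].$$

After processing each arrival, advance the clock for as long as one of these rules applies.

1. Some dyadic interval $I$ containing the current tick, with $|I|\le PT$, has estimated norm $\|f(I)\|>\sqrt{T|I|}$.
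2. The estimate $\hat L$ defined below exceeds $C_1\kappa T$, where $C_1$ is a large constant.

An arrival increases a norm by at most $1$. Rule 1 therefore ensures, for all dyadic $I$ with $|I|\le PT$ and all windows,
$$\|f(I)\|^2\le4T|I|,\qquad\|f(W(j,e))\|^2\le36TP2^j.\tag{7}$$

Define $\hat L=\sum_j\sum_cc\,\hat N_c(f(W_j))$, where $c$ ranges over the powers of two in $[2^j/4,n]$. Use (6) with $Q=36TP2^j$ and $\eta$ a small multiple of $1/\log n$. Then
$$\tfrac12\mathrm{Load}_{1/4}-\kappa T\le\hat L\le4\,\mathrm{Load}_{1/8}+\kappa T.$$
We keep one sketch for each $(j,c)$ and each of the last three epochs. This costs $O(\log^7n)$ bits.

**Lemma 7.** The clock never exceeds $PT/20$. At every arrival, $\mathrm{Load}_{1/4}=O(\kappa T)$.

*Proof.* A tick left because of rule 1 lies in a dyadic $I$ with $\|f(I)\|^2\ge T|I|/2$. The maximal such intervals are disjoint, and squared norms of nonnegative vectors are superadditive. So there are at most $2\|f\|^2/T\le PT/40$ such ticks.

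A tick left because of rule 2 has $\mathrm{Load}_{1/8}\ge(C_1-1)\kappa T/4$. An occurrence stays in $W_j$ for at most $3P2^j$ ticks, and item $y$ contributes at level $j$ only if $2^j\le8f_y$. Summed over all ticks, $\mathrm{Load}_{1/8}$ is therefore at most $48P\|f\|^2$. For large $C_1$, rule 2 accounts for at most $PT/40$ ticks.

Finally, rule 2 does not apply just before an arrival, and one arrival raises $\mathrm{Load}_{1/4}$ by at most $\sum_j(2^j/4+1)=O(T)$. ∎

The filter halts if a sketch failure drives the clock past this bound. For the analysis, fix the randomness used in this subsection so that all its estimates are correct. The stamps are then fixed and independent of all randomness below.

### 3.3 Tokens

Put $M=\kappa^8$, $G=\kappa^{40}$ and $K=C_2\kappa$, for a large constant $C_2$.

A 3-wise independent hash function gives each item $y$ a seed of $O(\log n)$ bits. The seed determines a uniform *fingerprint* $g(y)\in[G]$. Independently of the fingerprint, it *marks* each tick in $[0,3PT)$ for $y$ with probability $1/T$, pairwise independently. Let $V(j,e)$ be the set of items with a mark in $W(j,e)$. Then
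$$\Pr(y\in V(j,e))\le3P2^j/T.\tag{8}$$

The filter has $K$ slots for *tokens*. A token is a triple $(a,j,e)$, with $a\in[G]$, together with a counter.

To *create $a$ at level $j$*, insert $(a,j,e_j)$ with counter zero, unless it is already present. If this gives more than $K$ tokens, evict one of the lowest level. A token $(a,j,e)$ keeps its slot until it is removed, and it expires when epoch $e+1$ of level $j$ ends.

**Acceptance.** Item $y$ is accepted if a token of level $h$ has fingerprint $g(y)$.

**Activation.** For each $j\le h$, let $I$ be the current dyadic interval of length $2^j$. Track the restriction $v$ of $f(I)$ to the items with a mark in $I$. When $y$ arrives and $\underline v_y\ge2^j/2$, create $g(y)$ at level $j$.

**Promotion.** To *promote* a token $(a,j,e)$ with $j<h$, remove it and create $a$ at level $j+1$. This happens during epoch $e$ or $e+1$, so the new token's window contains $W(j,e)$.

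Promotions are timed as follows. Put $\Delta=2^j/\kappa^2$. During epochs $e$ and $e+1$, cut the arrivals from $V(j,e)$ into consecutive *pieces*. Each completed piece has a *value* for each fingerprint $a$. A token uses only pieces that begin after its creation.

* **Case $\Delta<1$.** Each arrival $y$ is a piece. Its value is $1$ for $g(y)$, with *contributor* $y$, and $0$ for other fingerprints. Token $(a,j,e)$ adds its values exactly and is promoted when they reach $2^j$.

* **Case $\Delta\ge1$.** A piece ends when its tracked norm reaches $\Delta$. Every piece then has norm at most $3\Delta$, and every completed piece has norm at least $\Delta/2$.

  Let $v$ be the restriction of the piece to fingerprint $a$. The value for $a$ is $z=\max_y\underline v_y$, replaced by $0$ if it is below $2^j/M$. A maximizer is the *contributor* of a nonzero value.

  The filter computes at most one value per piece. At the start of the piece, it chooses one of the $K$ slots uniformly. If that slot holds a token $(a,j,e)$, it tracks the corresponding $v$. At the end of the piece, it increments that token's counter with probability $z/(3\Delta)$, provided the token is still present. The token is promoted when its counter reaches $\lceil2^j/(3\Delta K)\rceil=\Theta(\kappa)$.

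Given the hash functions and sketches, the pieces and values are fixed. In the second case, the increments of a present token are independent Bernoulli variables with means $z/(3\Delta K)$. Since $\kappa\gg\log n$, Chernoff and union bounds show that whp every token below level $h$ satisfies:

> **(P)** It is not promoted before its values total $2^j/2$. If it remains present, it is promoted by the time they total $2\cdot2^j$.

We assume (P) and the correctness of all trackers, at an additive cost of $n^{-c}$ in probability.

A token takes $O(\log\log n)$ bits, because $e\in\{e_j-1,e_j\}$ can be stored in one bit. There are $O(\log n)$ trackers at any time. The filter therefore uses $O(\kappa\log\log n)$ bits.

### 3.4 There are few tokens

We use four notions. The first three refer to counts at the end of the stream.

* Item $y$ is *visible* in $(j,e)$ if $y\in V(j,e)$ and $f_y(W(j,e))\ge2^j/(2M)$.
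* It *collides* in $(j,e)$ if it is visible there and another visible item has the same fingerprint.
* It is *suspect* in $(j,e)$ if it is visible there and collides in some $(j',e')$ with $j'<j$ and $W(j',e')\subseteq W(j,e)$.
* It has *earned* $(j,e)$ at a given moment if, at that moment, $f_y(W(j,e))\ge2^j/4$ and $y$ has a mark in a dyadic $I\subseteq W(j,e)$ with $|I|\le2^j$ and $f_y(I)\ge|I|/2$.

**Lemma 8.** When a token $(a,j,e)$ is created, some item with fingerprint $a$ is suspect in $(j,e)$ or has earned it.

*Proof.* We use induction on creations. An activating item has earned the token it creates.

Consider a promotion of $(a,j,e)$, and let $y$ be the item given by induction. It is visible in $(j,e)$. Every contributor to the token has at least $2^j/M$ occurrences in the window, so it is visible in both the old and the new window.

If some contributor differs from $y$, it collides in the old window and is suspect in the new one. Otherwise, (P) shows that $y$ has at least $2^j/2$ occurrences in the old window. Then $y$ is suspect in the new window or has earned it, according to which held before. ∎

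**Lemma 9.** For fixed $(j,e)$, a suspect item exists with probability at most $\kappa^{-3}$. Given the seed of any item $x$, the same bound holds for suspect items other than $x$.

*Proof.* Write $W=W(j,e)$. By (7), a window of level $j'$ contains $O(M^2TP/2^{j'})$ items whose count is large enough for visibility. By (8) and 3-wise independence, a given such item $y$ collides there with probability
$$O\Big(\frac{P2^{j'}}T\cdot\frac{M^2P^2}G\Big).$$
Conditioning on the seed of $x\ne y$ adds at most $1$ to the term $M^2P^2$.

Item $y$ has a large enough count in at most $6Mf_y(W)/2^{j'}$ windows of level $j'$ inside $W$. Summing over $j'$, it is suspect with probability $O(f_y(W)M^3P^3\log n/(TG))$.

By (7), the items with $f_y(W)\ge2^j/(2M)$ have total count $O(MTP)$. The total probability is therefore $O(M^4P^4\log n/G)\le\kappa^{-3}$. ∎

**Lemma 10.** Fix an arrival and condition on the seed of an item $x$. Call a triple $(a,j,e)$ *current* if $e\in\{e_j-1,e_j\}$ at that arrival and the triple was created at or before it, whether or not it has been removed. With probability $1-O(\log n/\kappa)$, at most $K$ triples are current.

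*Proof.* By Lemma 9, we may assume that none of these $2(h+1)$ windows has a suspect item other than $x$.

For $y\ne x$, let $Y_{y,j}$ indicate that $y$ has earned $(j,e_j-1)$ or $(j,e_j)$. This requires $f_y(W_j)\ge2^j/4$. It also requires a mark in the union of the dyadic $I\subseteq W_j$ with $f_y(I)\ge|I|/2$. That union has at most $2f_y(W_j)$ ticks. By Lemma 7,
$$\mathbb E\sum_{y,j}Y_{y,j}\le2\,\mathrm{Load}_{1/4}/T=O(\kappa).$$
Pairwise independence across items bounds the variance by $O(\kappa\log n)$. So the sum is $O(\kappa)$, except with probability $O(\log n/\kappa)$.

By Lemma 8, the number of current triples is at most $2\sum Y_{y,j}+2(h+1)$. This is at most $K$ when $C_2$ is large. ∎

### 3.5 Proof of Proposition 6

**Part (b).** Every token of level $h$ has $e=0$. By Lemma 8, acceptance of $x$ requires either a suspect item in $(h,0)$, or an item $y$ with $f_y\ge T/4$ and $g(y)=g(x)$. There are at most $48\kappa$ items with $f_y\ge T/4$, and $x$ is not one of them. The probability is at most $\kappa^{-3}+48\kappa/G+n^{-c}\le1/\kappa$.

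**Part (a).** Let $\tau_1\le\dots\le\tau_{6T}$ be the stamps of the occurrences of $x$.

*Step 1: many occurrences are good starting points.* Call $r\le T$ *good* if
$$\tau_{r+d}-\tau_r\le Pd/10\quad\text{for all }1\le d\le6T-r.$$
Repeatedly take the first uncovered bad $r$ and a violating $d$, and cover $r,\dots,r+d-1$. The corresponding clock increments are disjoint. By Lemma 7, the chosen values $d$ sum to at most $T/2$. So at least $T/2$ occurrences are good.

*Step 2: activation at a good occurrence.* Call a dyadic interval $I$ *dense* if at least $|I|$ good occurrences have stamps in it. The maximal dense intervals are disjoint and cover all good occurrences. By maximality, each contains fewer than $2|I|$ good occurrences. Their total length therefore lies in $[T/4,T]$.

By pairwise independence and Bonferroni's inequality, $x$ has a mark in one of them with probability at least $7/32$. Condition on such a seed of $x$. Fix such an interval $I$, of length $2^{j_0}\le T$, and let $r$ be its last good occurrence.

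At occurrence $r$, the activation vector $v$ has $v_x\ge|I|$. By (7), its other coordinates have expected squared norm at most $4|I|^2$. With probability at least $3/4$, their norm is at most $4|I|$. In that case $\underline v_x\ge\frac34v_x$, and $g(x)$ is created at level $j_0$.

*Step 3: two likely events.* For each level $j\ge j_0$, call the epoch containing $\tau_r$ and the following epoch *relevant*. If $e$ is relevant, then $I\subseteq W(j,e)$, so $x\in V(j,e)$.

By (7), (8) and Markov's inequality, with probability $1-o(1)$ all relevant $(j,e)$ satisfy
$$\sum_{y\in V(j,e)\setminus\{x\}}f_y(W(j,e))^2\le\kappa^34^j,\qquad\sum_{\substack{y\in V(j,e)\setminus\{x\}\\ g(y)=g(x)}}f_y(W(j,e))^2\le\frac{4^j}{M^2}.\tag{9}$$

With probability $1-o(1)$, the conclusion of Lemma 10 also holds at the last arrival of every nonempty relevant epoch. Then no token of level $j$ is evicted during a relevant epoch of level $j$. Such an eviction would require $K+1$ tokens of level at least $j$, and all of them would be current at the last arrival of that epoch.

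*Step 4: climbing the levels.* We show by induction on $j\ge j_0$ that $g(x)$ is created at level $j$, possibly finding its token already present, between occurrences $r$ and $r+5\cdot2^j$.

Suppose this holds for some $j<h$. Since $r$ is good, occurrence $r+10\cdot2^j$ has stamp at most $\tau_r+P2^j$. Up to that occurrence, the token neither expires nor is evicted. So it suffices to show that $5\cdot2^j$ further occurrences of $x$ force a promotion. This is immediate if $\Delta<1$.

Let $\Delta\ge1$. Call a completed piece *rich* if it contains at least $2^{j+1}/M$ occurrences of $x$. By the second bound in (9), the value of a rich piece for $g(x)$ is at least half its number of occurrences of $x$.

In any other completed piece, the items other than $x$ have norm at least $\Delta/4$. By the first bound in (9), there are at most $16\kappa^7$ such pieces. Together they contain at most $32\cdot2^j/\kappa$ occurrences of $x$. At most $6\Delta$ more occurrences lie in the two partial pieces at the ends.

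The values therefore total at least $(5-o(1))2^j/2\ge2\cdot2^j$. By (P), the token is promoted, which completes the induction.

Thus $g(x)$ reaches level $h$ by occurrence $r+5T\le6T$. That token never expires and is not evicted. The success probability is at least $\frac7{32}\cdot\frac34-o(1)\ge\frac1{10}$. ∎

### 3.6 Proof of Theorem 1

We may assume $\varepsilon\ge n^{-1/2}$, since otherwise exact counting meets the bound.

Use an AMS sketch to track $\|f\|$ to within 1% at all times, with failure probability $\delta/3$. Fix its randomness so that it is correct. An arrival belongs to *phase $p$* if $2^p$ is the least power of two that is at least twice the largest estimate so far. During phase $p$,
$$\|f\|\le2^p\le5\|f\|.$$
Let $T_p$ be the largest power of two, possibly fractional, that is at most $\varepsilon2^p/100$. For a large constant $C_3$, put
$$R=\Big\lceil C_3\Big(\log\frac1{\varepsilon\delta}+\frac{\log n}{\log\log n}\Big)\Big\rceil.$$

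The algorithm keeps a table of items with exact counters. The estimate $\hat f_x$ is the counter of $x$, or $0$ if $x$ is absent.

**At the start of phase $p$,** delete the table entries below $T_p$ and discard all filters. If $T_p\ge2$, start $R$ independent repetitions. Each hashes the items pairwise independently into $\lceil C_3/(\varepsilon^2\kappa)\rceil$ buckets, and runs a fresh filter with parameter $T_p$ on each bucket.

**When $x$ arrives,** feed it to its filters. Admit it to the table if $T_p<2$ or if at least $R/40$ repetitions accept it. If it is in the table, increment its counter.

*Frequent items are admitted.* Let $T_p\ge2$, and suppose $x$ occurs at least $6T_p$ times in the phase. Consider the phase up to its $6T_p$-th occurrence. In each repetition, Markov's inequality shows that the bucket of $x$ has squared norm at most $\kappa T_p^2$ with probability at least $1/2$. So $x$ is accepted at that moment with probability at least $1/20$. It is therefore admitted by then, except with probability $e^{-\Omega(R)}$. There are $O(\varepsilon^{-2}\log n)$ such item–phase pairs, so the total failure probability is at most $\delta/3$.

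*Rare items are not admitted.* Let $T_p\ge2$. An item with fewer than $T_p/4$ occurrences in the phase is admitted in it with probability at most
$$2^R\kappa^{-R/40}\le\kappa^{-R/80}.$$
Summed over all items and phases, this is at most $\delta/3$.

*Error.* In phase $p$, the counter of an item loses at most $T_p$ by deletion and misses at most $6T_p$ occurrences. Summing over the phases so far gives
$$0\le f_x-\hat f_x\le14T_p\le\varepsilon\|f\|.$$

*Space.* Every item in the table has count at least $T_p/4$ by the end of the phase. So the table has at most $16\cdot4^p/T_p^2=O(\varepsilon^{-2})$ entries. We abort if it grows larger, which makes its $O(\varepsilon^{-2}\log n)$-bit bound hold on every execution.

The filters use $O(R(\varepsilon^{-2}+\kappa)\log\log n)$ bits. This also covers the hash functions and the norm sketch. Substituting $R$ and $\kappa$ proves Theorem 1. ∎
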